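# Correlations of electromagnetic fields in Sinai cavities without the random wave assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost all high-frequency modes of a three-dimensional Sinai cavity are homogeneous, isotropic and unpolarized. The transversal and longitudinal correlation functions, previously derived from a random wave assumption, therefore hold for individual modes, as does a nonzero electric–magnetic correlation. The main step is to show that convex conductors leave no polarization of the rays invariant.

&nbsp;

For scalar waves, the two-point function of the random wave model [1] has a rigorous basis. The quantum ergodicity theorem [2], extended to billiards in [3,4], says that ergodic ray dynamics spreads almost all eigenfunctions uniformly over the energy shell. The Bessel correlation function follows by Fourier transformation.

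For electromagnetic fields, Eckhardt, Dörr, Kuhl and Stöckmann [5] obtained the correlation tensor by assuming random directions and random polarizations. The theory of reverberation chambers and Rayleigh channels uses the same assumption [6]. Ray ergodicity does not by itself justify it, because a ray carries its polarization deterministically and might conserve some part of it. What is needed is ergodicity of rays and polarization together, as for particles with spin [7]. Jakobson and Strohmaier [8] proved a theorem of this kind for Maxwell fields of fixed helicity, but on manifolds without boundary and assuming an ergodic frame flow. For three-dimensional dispersing billiards, ergodicity is known for algebraic scatterers [9,10] or under a growth condition [11], and exponential mixing for spheres with finite horizon [12]. These results concern the rays alone.

Here we remove the assumption for all Sinai cavities with smooth, strictly convex conductors. To our knowledge this is the first proof of the correlation tensor of [5] for the modes of a metallic cavity. We first show that an invariant polarization must have a square integrable gradient. This step combines Hopf's argument with a tail estimate modelled on Sinai and Chernov [9] and the gluing construction of Burago, Ferleger and Kononenko [13]. Tangent rays then exclude circular polarization. Linear polarization is excluded by a topological obstruction of the kind Brin and Gromov used for frame flows [14]. The passage from rays to modes follows the scheme of [4,7,8].

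Consider a triply periodic array of disjoint compact convex bodies, with a finite nonzero number per cell. Their surfaces are $C^\infty$ and have positive principal curvatures. Infinite free corridors are allowed. A *Sinai cavity* $\Omega$ is either the exterior $X$ of the bodies in the torus, or the part of the exterior inside a rectangular box whose six walls are mirror planes of the array. All surfaces are perfect conductors. Examples are a box with a spherical octant in a corner, with hemispheres on its walls, or with any number of freely placed bodies of this kind.

Let $\mathbf E_j$ be any complete orthogonal set of real modes with wave numbers $0<k_1\le k_2\le\dots$, and let $\mathbf B_j=k_j^{-1}\nabla\times\mathbf E_j$. Write $\langle\cdot\rangle_D$ for the spatial average over $D$, normalize by $\langle|\mathbf E_j|^2\rangle_\Omega=3$, and put $\mathbf x_\pm=\mathbf x\pm\mathbf r/2$. The fields are set to zero outside $\Omega$. Our result is the following.

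*In every Sinai cavity there is a sequence of modes of density one along which*

$$
\langle \mathbf E(\mathbf x_+)\otimes\mathbf E(\mathbf x_-)\rangle_D=f_\perp(kr)\,(1-\hat{\mathbf r}\otimes\hat{\mathbf r})+f_\parallel(kr)\,\hat{\mathbf r}\otimes\hat{\mathbf r}+o(1),\tag{1}
$$

*the same holds for $\mathbf B$, and*

$$
\langle E_\alpha(\mathbf x_+)B_\beta(\mathbf x_-)\rangle_D=f_\times(kr)\,\epsilon_{\alpha\beta\gamma}\hat r_\gamma+o(1).\tag{2}
$$

*The convergence is uniform for bounded $kr$, and $D\subset\Omega$ is any region of positive volume whose boundary has zero volume. In terms of spherical Bessel functions,*

$$
f_\perp(t)=\frac32\Big(j_0(t)-\frac{j_1(t)}t\Big),\qquad f_\parallel(t)=\frac{3j_1(t)}t,\qquad f_\times(t)=\frac32\,j_1(t).\tag{3}
$$

We begin with the rays in $X$. Let $\nu$ be the outward normal of the bodies and $\tau_*>0$ the least distance between two of them. The collision space $M$ consists of the pairs $z=(q,v)$ of a surface point and a unit vector with $c=v\cdot\nu(q)>0$. The billiard map $T$ preserves $dm=c\,dq\,dv$. Orbits $T^nz=(q_n,v_n)$ are followed in $\mathbb R^3$, and flight $n$ leads from $q_n$ to $q_{n+1}$.

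A *field* $a(z)$ is a Hermitian $3\times3$ matrix function with $av=0$. It is transported by

$$
(\mathcal Ta)(z)=R(q_1)\,a(Tz)\,R(q_1),\qquad R=1-2\,\nu\otimes\nu .\tag{4}
$$

With $\Pi=1-v\otimes v$, every field has a Stokes decomposition

$$
a=a_I\,\Pi+a_C\,i[v\times]+a_L\tag{5}
$$

into intensity, circular polarization and linear polarization, where $a_L$ is real, symmetric and traceless. The unitary operator $\mathcal T$ preserves this decomposition. It sends $a_I$ to $a_I\circ T$ and $a_C$ to $-a_C\circ T$. We shall prove:

**(P)** *The only square integrable fields invariant under $\mathcal T$ are the constant multiples of $\Pi$.*

The intensity part of (P) is ray ergodicity. We need not assume it, since it comes out of the same argument.

Some facts about tangencies are needed first. A ray that only touches a body is continued straight on, without counting a collision. Then $T$ is defined everywhere: the line of any $z\in M$ passes through the interior of a body, and by recurrence of straight motion on the torus it enters another. Call $z$ *regular* if its orbit has no tangency.

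Modulo the lattice, the tangent lines form a compact three-dimensional manifold $\Gamma$. Near a line tangent at $y$, the signed distance $\sigma$ of a line from the body is smooth. Its differential is the normal displacement of the line at $y$, so its Hamiltonian vector field turns the line about $y$. Pulling $\sigma$ back through finitely many reflections shows that the nonregular points lie on countably many smooth hypersurfaces.

The hypersurfaces belonging to two tangencies of one orbit are transversal. Otherwise, reflections being symplectic, an infinitesimal pencil of rays would be focused at both tangency points, and convex mirrors never refocus a diverging pencil. Orbits with two tangencies therefore have codimension two. Almost every line in $\Gamma$ is dense on the torus, so it reaches a body in both directions, and by the above it does so transversally.

To compare orbits, take a sequence of bodies with $K_{n+1}\ne K_n$. Call a polygon with vertices $p_n\in K_n$ and unit directions $w_n$ from $p_n$ to $p_{n+1}$ a *chain* if, at each inner vertex,

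$$
(w_n-w_{n-1})\cdot(p_n-y)\ge0\qquad\text{for all }y\in K_n .\tag{6}
$$

Length is a convex function of the vertices, and (6) says that each finite piece minimizes it with fixed ends. Infinite chains thus exist as limits of finite minimizers. Orbits are chains, since $v_n-v_{n-1}=2c_n\nu(q_n)$. Conversely, a chain is an orbit if $w_n\neq w_{n-1}$ at every vertex and no segment meets a third body.

For a chain and an orbit through the same bodies, put $\xi_n=p_n-q_n$ and $\eta_n=w_n-v_n$, and let $\tau_n',\tau_n$ be the segment lengths. Positive curvature gives a $\kappa>0$ with $\nu(q)\cdot(q-y)\ge\kappa|q-y|^2$ for $q\in\partial K$ and $y\in K$. Hence

$$
\begin{aligned}
(\eta_n-\eta_{n-1})\cdot\xi_n&\ge2\kappa c_n|\xi_n|^2,\\
\eta_n\cdot(\xi_{n+1}-\xi_n)&=\tfrac12(\tau_n+\tau_n')|\eta_n|^2\ge\tau_*|\eta_n|^2 .
\end{aligned}\tag{7}
$$

For two chains the same holds with $c_n$ replaced by zero. The sequence $\eta_0\cdot\xi_0,\ \eta_0\cdot\xi_1,\ \eta_1\cdot\xi_1,\dots$ is increasing and bounded. This forces $\eta_n\to0$, so its limit is zero. With $S_n=\sum_{l\ge n}(c_l|\xi_l|^2+|\eta_l|^2)$ we get

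$$
|\eta_n|^2+S_{n+1}\lesssim-\eta_n\cdot\xi_n\le-\eta_{n-1}\cdot\xi_n .\tag{8}
$$

Fix $\varepsilon>0$ and call the collisions in $U=\{c>\varepsilon\}$ *steep*. The constants implied by $\lesssim$ may depend on the array and on $\varepsilon$. Take regular $z,z'\in U$ with $|z-z'|\le\delta$, where $\delta$ is small. Form a chain through the bodies visited by $z$ for $n\le0$ and by $z'$ for $n\ge0$. Let $\xi,\eta$ be its deviations from the orbit of $z'$, and $\tilde\xi,\tilde\eta$ those from the orbit of $z$. Summing (7) over the past gives $\tilde\eta_0\cdot\tilde\xi_0\ge2\kappa\varepsilon|\tilde\xi_0|^2$. Together with (8),

$$
|\tilde\xi_0|^2+|\eta_0|^2+S_1\lesssim(\tilde\eta_0-\eta_0)\cdot\tilde\xi_0+\eta_0\cdot(\tilde\xi_0-\xi_0)\le\delta\,(|\tilde\xi_0|+|\eta_0|).\tag{9}
$$

Thus $S_0\lesssim\delta^2$. At a steep collision (8) gives $S_{n+1}\lesssim S_n-S_{n+1}$, so $S_{n+1}\le\lambda^2S_n$ with a fixed $\lambda<1$. If $s_n$ counts the steep collisions among $1,\dots,n$, then

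$$
S_n\lesssim\delta^2\lambda^{2s_n}.\tag{10}
$$

Near grazing this controls $\xi_n$ poorly, and we use the construction of [13]. Take copies $Y_n$ of $\mathbb R^3$, $n\geq 0$, and glue $Y_{n-1}$ to $Y_n$ along $K_n$. By Reshetnyak's theorem the result is a CAT(0) space. If segment $n$ is drawn in $Y_n$, the chain and the orbit are geodesics, by their minimizing property. The distance from a point moving along the chain to the orbit is convex and bounded, hence nonincreasing. After vertex $l$ it is therefore at most $|\xi_l|$.

This also gives decay that is uniform in the orbit. The vertex $p_l$ lies within $O(\delta)$ of flight $l'$, where $l'=l-1$ or $l$. So $\xi_l=tv_{l'}+O(\delta)$ with bounded $t$. Since $\eta_{l'}\cdot v_{l'}=-|\eta_{l'}|^2/2$, (8) yields $S_{l+1}\lesssim\delta(|\eta_{l-1}|+|\eta_l|)$. Squaring and summing over $l<n$ gives $S_n\lesssim\delta^2n^{-1/2}$. Now use the distance bound twice, with $l$ the last steep collision and with $l=n$. The distance $d_n$ from any point of segment $n$ to the orbit satisfies

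$$
d_n\lesssim\delta\,\ell_n,\qquad \ell_n=\min\big(\lambda^{s_n},\;c_n^{-1/2}n^{-1/4}\big),\tag{11}
$$

with the second entry omitted for $n=0$.

Let $\rho_n$ be the distance of flight $n$ from all bodies other than the two it joins. Call the flight *$\delta$-unsafe* if

$$
\rho_n\le\delta\ell_n\qquad\text{or}\qquad c_n\le\delta\lambda^{s_n}.\tag{12}
$$

If segment $n$ meets a third body, it does so at distance at least $\tau_*$ from the gluing sets, and so $\rho_n\le d_n$. If $w_n=w_{n-1}$, then $2c_n\le|\eta_n|+|\eta_{n-1}|\lesssim\delta\lambda^{s_n}$. Time reversal gives the same statements for the past of $z$. Hence, for a sufficiently large constant $L$, the chain can fail to be an orbit only at $L\delta$-unsafe flights.

Unsafe flights are rare. Let $Z_N(\delta)\subset U$ be the set of points with a $\delta$-unsafe flight numbered $n\ge N$, in the future or the past. We claim that

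$$
\beta_N=\limsup_{\delta\to0}\frac{m(Z_N(\delta))}{\delta}\quad\text{is finite, and}\quad\lim_{N\to\infty}\beta_N=0.\tag{13}
$$

A point $z\in U$ is recovered from $T^nz$ and $s_n$ by counting steep collisions backwards. For fixed $s$, the sets $T^n\{z\in U:s_n=s\}$ are therefore disjoint. By invariance of $m$,

$$
m(Z_N(\delta))\le2\sum_{s\ge0}\Big[m\big\{\rho\le\delta\min(\lambda^s,c^{-1/2}N^{-1/4})\big\}+m\{c\le\delta\lambda^s\}\Big].
$$

The second terms sum to $O(\delta^2)$. A flight with $\rho<\tau_*$ is obtained by lifting a tangent line $\gamma\in\Gamma$ by $\rho$ along the normal, and $m$ has bounded density in the coordinates $(\gamma,\rho)$. As $\rho\to0$, the cosine at the start of this flight tends to a limit $c(\gamma)>0$ for almost every $\gamma$. Dominated convergence gives

$$
\beta_N\lesssim\sum_{s\ge0}\int_\Gamma\min\big(\lambda^s,c(\gamma)^{-1/2}N^{-1/4}\big)\,d\gamma ,
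$$

which proves (13).

We now apply Hopf's argument to polarization. Let $a$ be a continuous field of compact support with $\|a\|\le1$, and let $A$ be its projection on the invariant fields. By Birkhoff's theorem for the $O(3)$ extension of $T$, almost everywhere $A$ equals both the forward and the backward mean of $\mathcal T^na$.

Suppose the chain formed from $z,z'$ is an orbit, with initial point $z''$. We need this equality of means at $z''$. For this we use the theorem of Katok and Strelcyn [15], in its standard application to dispersing billiards [9,10], which requires neither algebraicity nor finite horizon. For almost every $z$, the points whose orbits approach that of $z$ exponentially in the future, or in the past, form countable unions of smooth surfaces $W^s(z)$ and $W^u(z)$. These families are absolutely continuous. That is, a null set meets almost every $W^u(z)$ in zero area, and the points whose $W^s$ crosses a given surface transversally within a given set of zero area form a null set.

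Almost surely $s_n/n$ has a positive limit, and $c_n\ge1/n$ eventually by the Borel–Cantelli lemma. By (10), $z''$ then lies in $W^u(z)\cap W^s(z')$. The intersection is transversal because $\eta\cdot\xi$ has opposite signs on the two surfaces. So, for almost every pair, $z''$ avoids any prescribed null set.

The products of reflection matrices along the futures of $z''$ and $z'$ differ by at most a constant times $\sum|\xi_n|$. Since $\xi_n,\eta_n\to0$, the same bound holds for the difference of the forward means. Let $F$ be the first return map to $U$, and let $H=\sum_{n:\,s_n=0}1/c_n$. Then $\int_UH\,dm\le\int_Mc^{-1}dm<\infty$. Applying the Cauchy–Schwarz inequality and (10) between successive steep collisions gives

$$
\sum_{n\ge0}|\xi_n|\lesssim\delta\sum_{s\ge0}\lambda^sH(F^sz')^{1/2}.
$$

The sum on the right is in $L^2(U)$, because $F$ preserves $m$. Treating the past in the same way, we obtain a function $g\in L^2(U)$ such that

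$$
\|A(z)-A(z')\|\le\delta\,[g(z)+g(z')]\tag{14}
$$

for almost every pair whose chain is an orbit. For the coefficients $A_I$ and $A_C$, which do not involve the reflection matrices, (14) holds with $g=0$.

Next we turn (14) into a bound on the distributional derivative $DA$. Mollify $A$ on the scale $\delta$ in a chart. The gradient of the mollified field is bounded by a constant times $\delta^{-1}$ times the mean of $\|A(z)-A(z')\|$ over pairs in a $\delta$-ball. For a compact set $Q$ and an open set $O\supset Q$ it follows that

$$
|DA|(Q)\lesssim\int_Og\,dm+\limsup_{\delta\to0}\delta^{-1}m\big(O\cap Z_0(L\delta)\big).
$$

By (13), $A$ has locally bounded variation. If $Q$ consists of regular points and $O$ is small enough, the first $N$ flights are safe throughout $O$ for small $\delta$. We may then replace $Z_0$ by $Z_N$. Shrinking $O$ and letting $N\to\infty$ gives

$$
|DA|\lesssim g\,dm\qquad\text{on the set of regular points.}\tag{15}
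$$

It remains to treat the tangency hypersurfaces. A function of bounded variation has one-sided limits in measure, $A_\pm$, at almost every point of a smooth hypersurface. Its derivative restricted to the hypersurface is the jump $A_+-A_-$ times the normal and the area element [16]. We must therefore show that $A_+=A_-$ at almost every point $z_0$ with exactly one tangency. By time reversal, let that tangency lie in the past, at the point $y$. The hypersurface is $\{\sigma=0\}$, and nearby orbits with $\sigma>0$ miss the grazed body.

Let $V_\delta$ be the ball of radius $L\delta$ about $z_0$ and set

$$
\theta_N(z_0)=\liminf_{\delta\to0}\delta^{-4}\,m\big(V_\delta\cap[\,Z_N(L\delta)\cup\{g>\delta^{-3/4}\}\,]\big).
$$

Here $m\{g>\delta^{-3/4}\}=O(\delta^{3/2})$. By Fubini's theorem and Fatou's lemma, the integral of $\theta_N$ over a compact piece of the hypersurface is at most a constant times $\beta_N$. Since $\theta_N$ decreases with $N$, it tends to zero for almost every $z_0$. For large $N$ and a suitable sequence $\delta\to0$, all but an arbitrarily small fraction of $V_\delta$ thus consists of *good* points. These are regular, lie outside $Z_N(L\delta)$, have $\delta g\le\delta^{1/4}$, and have $A=A_\pm+o(1)$ according to their side.

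Choose a good $z'$ with $\sigma(z')<0$ and $|z'-z_0|\le\delta$, such that almost no $z$ forms an exceptional pair with it in (14). Construct a chain that starts at $y+\delta\nu(y)$, visits the bodies of $z_0$ up to time zero, and then visits those of $z'$. Compare it with $z_0$ up to time zero and with $z'$ afterwards. Let $\eta_*$ be the deviation of its first direction. The summation leading to (9) now has an additional term $|\eta_*|^2$ on the left and $\delta|\eta_*|$ on the right. All deviations up to time zero are therefore $O(\delta)$, and the chain reflects properly at these vertices. Its state $u$ at time zero satisfies

$$
|u-z_0|\lesssim\delta,\qquad\sigma(u)=\delta+O(\delta^2).\tag{16}
$$

Now choose a good $z$ within $b\delta$ of $u$, forming a nonexceptional pair with $z'$. The small constant $b$ depends only on $z_0$ and is fixed before $N$. We take $L$ large enough to cover the constant in (16). Let $z''$ be the state at time zero of the chain formed from $z,z'$. Applying (9) with the chain of $u$ as the reference for the future gives $|z''-u|\lesssim b\delta$. For small $b$, (16) then implies $\sigma(z)>0$ and $\sigma(z'')>0$.

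This chain is an orbit. Its first $N$ segments in each direction converge to those of $z_0$, and it misses the only grazed body because $\sigma(z'')>0$. All later flights are safe. Hence (14) applies, and $\delta\to0$ gives $A_+=A_-$.

So (15) holds on all of $U$. As $\varepsilon$ was arbitrary, $A$ has a locally square integrable gradient on $M$. Moreover $A_I$ and $A_C$ have zero gradient, and are constant on the connected set of rays leaving any one body.

The three Stokes components can now be determined. Invariance gives $A_I$ the same value on two bodies joined by a flight without tangency. If the bodies fell into two classes with different values, the shortest segment between the classes would be such a flight. So $A_I$ is constant. Since $a$ ranges over a dense set, $T$ is ergodic.

The coefficient $A_C$ has opposite values on two bodies joined by such a flight. Take a typical line tangent to $K$, ending on $K'$ and $K''$. Moving it slightly outwards joins $K'$ to $K''$. Moving it slightly inwards joins $K'$ to $K$ and $K$ to $K''$. Three pairwise opposite numbers vanish, so $A_C=0$.

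The norm of $A_L$ is invariant, hence constant by ergodicity. For $x$ inside a body, let $\psi(v)$ be the value of $A_L$ on the ray from $x$ in direction $v$, at the point where it leaves the body. The map from $(x,v)$ to $M$ is a submersion. For almost every $x$, therefore, $\psi$ has constant norm and a square integrable gradient on the sphere of directions. Traceless symmetric tangent tensors on the unit sphere form a complex line bundle whose curvature is twice the area form. With a suitable orientation, Stokes' theorem for $\mathrm{Im}(\bar\psi\nabla\psi)$ gives

$$
\int_{S^2}|\psi|^2\,dv=\int_{S^2}\mathrm{Im}\big(\overline{\nabla_1\psi}\,\nabla_2\psi\big)\,dv,\tag{17}
$$

where $\nabla_{1,2}$ are covariant derivatives in orthonormal directions. By density, (17) extends to sections with square integrable gradient. If $|\psi|$ were a nonzero constant, both derivatives would be real multiples of $i\psi$, and the right side would vanish. Thus $A_L=0$, and (P) is proved.

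We turn to the modes of $X$. Let $\mu$ be the normalized measure on $X\times S^2$ and $\Phi^t$ the billiard flow. For a smooth matrix symbol $a(\mathbf x,v)$ supported away from the conductors, let $\mathrm{Op}(a)$ be a corresponding pseudodifferential operator of order zero, and put

$$
W_j(a)=(\mathbf E_j,\mathrm{Op}(a)\mathbf E_j)/\|\mathbf E_j\|^2 .
$$

Since $\nabla\cdot\mathbf E_j=0$, we have $W_j(a)=W_j(\Pi a\Pi)+o(1)$. It suffices to consider Hermitian $a=\Pi a\Pi$.

The modes are eigenfunctions of the vector Laplacian with the elliptic boundary conditions $\mathbf E_{\rm tan}=0$ and $\nabla\cdot\mathbf E=0$. Its other eigenfunctions are the gradients of Dirichlet eigenfunctions and finitely many zero modes. Its counting function and interior local Weyl law are, to leading order, those of three scalar fields, and the gradients account for one of the three. So the mean of $W_j(\chi)$ over $j$ tends to $\int\chi\,d\mu$ for scalar $\chi$. By Gårding's inequality,

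$$
\limsup_{J\to\infty}\frac1J\sum_{j\le J}|W_j(a)|\le\int\|a\|\,d\mu .\tag{18}
$$

Along rays without tangency, the wave group is given by the geometrical optics parametrix [17]. In free flight each Cartesian component obeys the scalar transport equation. At a wall, the incident and reflected amplitudes satisfy $(e+e')_{\rm tan}=0$ and $v\cdot e+Rv\cdot e'=0$, so that $e'=-Re$. Because $v\cdot\nu\neq0$, the corresponding inhomogeneous equations can be solved to every order. The parametrix thus differs at leading order from the scalar one of [4] only by the product $P_t$ of the reflection matrices, up to sign. Egorov's theorem gives

$$
W_j(a)=W_j(a_t)+o(1),\qquad a_t=P_t^{\mathsf T}\,(a\circ\Phi^t)\,P_t,\tag{19}
$$

provided the rays concerned have no tangency and start and end away from the conductors.

A field invariant under $a\mapsto a_t$ is constant along flights and defines a $\mathcal T$-invariant field on $M$. By (P) and the mean ergodic theorem, the time average of $a_t$ converges in $L^2$ to $\bar a\,\Pi$, where $\bar a=\frac12\int\mathrm{tr}\,a\,d\mu$.

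Given $\zeta>0$, choose times $t_1,\dots,t_n$ such that $a'=n^{-1}\sum_la_{t_l}$ has $\int\|a'-\bar a\Pi\|\,d\mu<\zeta$. The initial points for which (19) applies at all these times form an open set of full measure. Take a smooth $\chi$ supported in this set with $0\le\chi\le1$ and $\int\chi\,d\mu>1-\zeta$. Then

$$
\begin{aligned}
W_j(a)-\bar a={}&\frac1n\sum_lW_j\big((1-\chi\circ\Phi^{-t_l})a\big)+W_j\big(\chi(a'-\bar a\Pi)\big)\\
&+\bar a\,\big(W_j(\chi)-1\big)+o(1).
\end{aligned}
$$

By (18), the first two terms have mean modulus $O(\zeta)$. So does the third, because $W_j(\chi)\le1+o(1)$ and its mean exceeds $1-\zeta$. The mean of $|W_j(a)-\bar a|$ therefore tends to zero. Diagonal extraction over a countable dense set of symbols gives one sequence of density one along which, for all $a$,

$$
W_j(a)\longrightarrow\frac12\int\mathrm{tr}(\Pi a)\,d\mu .\tag{20}
$$

These modes are uniform in position and direction, and unpolarized.

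A box is reduced to the torus by images. Continuing a mode across each wall with the rule $\mathbf E\mapsto-R\mathbf E$ gives a mode of $X$ and preserves orthogonality. We complete the continued modes to a basis of modes of $X$. The box contains of the order of $k^3$ disjoint balls of radius proportional to $1/k$, each supporting a divergence-free test field with Rayleigh quotient below $k^2$. By the minimax principle its modes are a positive fraction of those of $X$. Hence (20) holds for almost all of them.

The correlation functions follow from (20). The modes solve the Helmholtz equation, so a shift by $\mathbf r$ acts on them with the symbol $e^{ikv\cdot\mathbf r}$, and $k^{-1}\nabla\times$ acts with the symbol $i[v\times]$. With a smooth weight in place of $D$, the left side of (1) tends to

$$
\frac32\int\Pi\,e^{ikv\cdot\mathbf r}\,\frac{dv}{4\pi}=\frac32\big(1+k^{-2}\nabla\otimes\nabla\big)\,j_0(kr),\tag{21}
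$$

which is the tensor in (1). The magnetic tensor is the same, because $[v\times]\Pi[v\times]^{\mathsf T}=\Pi$. The mixed tensor tends to

$$
-\frac{3i}2\,\epsilon_{\alpha\beta\gamma}\int v_\gamma\,e^{ikv\cdot\mathbf r}\,\frac{dv}{4\pi}=\frac32\,j_1(kr)\,\epsilon_{\alpha\beta\gamma}\hat r_\gamma .\tag{22}
$$

Interior gradient bounds give equicontinuity in $k\mathbf r$, and hence uniform convergence. Finally, $\|\mathbf B_j\|=\|\mathbf E_j\|$, and the limit (20) accounts for the whole norm. Neither field can then concentrate at the conductors or at the boundary of $D$. The smooth weight may be replaced by the indicator of $D$, which completes the proof of (1)–(3).

Equation (2) matters for measurements with a perturbing bead, where the frequency shift is proportional to $\mathbf B^2-2\mathbf E^2$. Reference [5] treats the two fields as uncorrelated. They are so at coinciding points, but not at a general separation, as is known within plane wave models [6]. If one additionally *assumes* jointly Gaussian fields, Wick's rule gives the covariance $4f_\times^2$ between $\mathbf E^2(\mathbf x_+)$ and $\mathbf B^2(\mathbf x_-)$. The normalized correlation of the shifts becomes

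$$
\frac{20}{39}f_\perp^2+\frac{10}{39}f_\parallel^2-\frac{16}{39}f_\times^2+\frac3{13},\tag{23}
$$

whose third term is absent from [5]. Unlike (1) and (2), this formula is conditional, since (20) does not control fourth moments. We have not compared it with data.

In conclusion, the two-point correlations of almost all modes of a Sinai cavity follow from Maxwell's equations with no statistical hypothesis. A single strictly convex conductor of any fixed size in a rectangular box is enough. The argument gives no rate of convergence and allows exceptional modes of density zero, such as bouncing ball modes. It does not cover focusing walls, or the Gaussian statistics needed for intensity correlations.

&nbsp;

[1] M. V. Berry, J. Phys. A **10**, 2083 (1977).

[2] A. I. Shnirelman, Usp. Mat. Nauk **29**(6), 181 (1974); Y. Colin de Verdière, Commun. Math. Phys. **102**, 497 (1985); S. Zelditch, Duke Math. J. **55**, 919 (1987).

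[3] P. Gérard and E. Leichtnam, Duke Math. J. **71**, 559 (1993).

[4] S. Zelditch and M. Zworski, Commun. Math. Phys. **175**, 673 (1996).

[5] B. Eckhardt, U. Dörr, U. Kuhl and H.-J. Stöckmann, Europhys. Lett. **46**, 134 (1999).

[6] D. A. Hill and J. M. Ladbury, IEEE Trans. Electromagn. Compat. **44**, 95 (2002); Ph. De Doncker, Prog. Electromagn. Res. **40**, 55 (2003).

[7] J. Bolte and R. Glaser, Nonlinearity **13**, 1987 (2000).

[8] D. Jakobson and A. Strohmaier, Commun. Math. Phys. **270**, 813 (2007).

[9] Ya. G. Sinai and N. I. Chernov, Russ. Math. Surv. **42**(3), 181 (1987); A. Krámli, N. Simányi and D. Szász, Commun. Math. Phys. **129**, 535 (1990).

[10] P. Bálint, N. Chernov, D. Szász and I. P. Tóth, Ann. Henri Poincaré **3**, 451 (2002).

[11] P. Bachurin, P. Bálint and I. P. Tóth, Israel J. Math. **167**, 155 (2008).

[12] G. Canestrari, S. Chen and C. Liverani, arXiv:2612.34990 (2026).

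[13] D. Burago, S. Ferleger and A. Kononenko, Ann. Math. **147**, 695 (1998).

[14] M. Brin and M. Gromov, Invent. Math. **60**, 1 (1980).

[15] A. Katok and J.-M. Strelcyn, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Mathematics 1222 (Springer, 1986), Parts I and II.

[16] L. Ambrosio, N. Fusco and D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems* (Oxford, 2000), Chap. 3.

[17] J. Chazarain, C. R. Acad. Sci. Paris A **276**, 1213 (1973); M. E. Taylor, Commun. Pure Appl. Math. **28**, 457 (1975).
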